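\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{claim}{Claim}
\newtheorem*{lemma*}{Lemma}
\newtheorem*{claim*}{Claim}

\newcommand{\bool}{\{0,1\}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\caln}{\mathcal{N}}

\begin{document}

\title{Subexponential Depth-3 Upper Bounds \\ for Algebraic Refutations and Linear-Size Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Ideal Proof System (IPS) refutes a CNF formula by exhibiting an arithmetic circuit for a Nullstellensatz certificate. If the circuit has depth $2$, some formulas of constant width on $n$ variables require size $2^{\Omega(n)}$. Following the recent refutation of the Exponential Time Hypothesis, it is known that unrestricted circuits of size $2^{o(n)}$ always suffice. We determine the depth at which the change occurs in characteristic zero. For every fixed $k$, we prove that:
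\begin{itemize}
\item Over any field of characteristic zero, every unsatisfiable $k$-CNF has an IPS refutation of \emph{depth $3$} and size $2^{o(n)}$.
\item Over any field, every unsatisfiable $k$-CNF has a \emph{multilinear} IPS refutation of depth $4$ and size $2^{o(n)}$.
\end{itemize}
The refutations are linear in the axioms and do not use the Boolean axioms. Both come from a structure theorem: a tensor network with $O(n)$ edges and small degrees, whose vertices depend on small disjoint sets of variables, equals a sum of $2^{o(n)}$ products of polynomials in disjoint sets of $o(n)$ variables. The proof adapts the crossing identity behind one of the new satisfiability algorithms.

The structure theorem also applies to Boolean circuits. Every circuit of size $s$, of any depth, is equivalent to an $\mathrm{XOR}\circ\mathrm{AND}\circ\mathrm{OR}$ circuit of size $2^{o(s)}$. Thus the logarithmic-depth hypothesis in Valiant's depth reduction can be dropped if the top gate is allowed to be a parity.
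\end{abstract}

\tableofcontents

\section{Introduction}

An unsatisfiable $k$-CNF on $n$ variables can be refuted in size $2^n \cdot \mathrm{poly}(n)$ by going through all assignments. In the classical weak proof systems, only the constant in the exponent can be improved. Random $3$-CNFs of constant density need size $2^{\Omega(n)}$ in resolution~\cite{CS88} and in polynomial calculus over every field~\cite{IPS99,AR03}. It is natural to ask how strong a proof system must be for such \emph{truly exponential} lower bounds to fail.

The Ideal Proof System of Grochow and Pitassi~\cite{GP18} gives a convenient scale for this question. An IPS refutation is one arithmetic circuit, so every circuit class yields a proof system. Depth-$2$ circuits give essentially the Nullstellensatz system, which has truly exponential lower bounds. Restricted circuit classes beyond depth $2$, in particular multilinear formulas and constant-depth circuits, have been the main target of lower-bound work on IPS~\cite{FSTW21,AF22,GHT22}.

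In October 2026, two preprints~\cite{Ope26,Cla26} gave $2^{o(n)}$-time algorithms for counting the satisfying assignments of a $k$-CNF, thereby refuting the Exponential Time Hypothesis. Gaspers~\cite{Gas26} gave a short account of the second algorithm and extended it to arbitrary commutative rings. Uezato and Sonoda~\cite{US26} then proved that every unsatisfiable $3$-CNF has threshold Frege and Frege refutations of size $2^{o(n)}$. They deduced the same bound for IPS with unrestricted circuits over every field, and they also discuss an earlier IPS construction in characteristic different from two. They ask which proof systems refute all unsatisfiable $3$-CNFs in size $2^{o(n)}$.

General simulations do not carry these bounds down to depth $3$. Constant-depth algebraic proofs can simulate threshold reasoning~\cite{IMP20}, but at a larger depth. The chasm at depth $3$ of Gupta, Kamath, Kayal and Saptharishi~\cite{GKKS16} converts a circuit of size $s$ and degree $d$ into a depth-$3$ circuit, but its bound has an exponent of at least $\sqrt{d \log s \log n}$. For $d = n$ and $s = 2^{n/\sqrt{\log n}}$ this is worse than brute force.

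In this paper we show that depth $3$ is nevertheless enough. Throughout, logarithms are binary and
\[
c := 1/250.
\]

\begin{theorem}[Depth $3$ in characteristic zero]\label{thm:three}
Fix $k \geq 3$. Over any field of characteristic zero, every unsatisfiable $k$-CNF on $n$ variables has a $\Sigma\Pi\Sigma$ IPS refutation of size
\[
2^{O_k\left(n/(\log n)^{c/(k+1)}\right)}.
\]
\end{theorem}

\begin{theorem}[Multilinear depth $4$ over every field]\label{thm:four}
Fix $k \geq 3$. Over any field, every unsatisfiable $k$-CNF on $n$ variables has an IPS refutation that is a syntactically multilinear $\Sigma\Pi\Sigma\Pi$ formula of size
\[
2^{O_k\left(n/(\log n)^{c/(k+1)}\right)}.
\]
\end{theorem}

In both theorems the refutation is linear in the axioms and does not use the Boolean axioms. For formulas with $O(n)$ clauses, such as random $3$-CNFs of constant density, the exponent improves to $O(n/(\log n)^c)$. The bounds also hold if constants are charged by their bit length. We have not optimized $c$.

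Since depth $2$ requires size $2^{\Omega(n)}$ (Claim~\ref{claim:two}), Theorem~\ref{thm:three} answers the question of~\cite{US26} for IPS of every depth in characteristic zero: all formulas of constant width have refutations of size $2^{o(n)}$ \emph{if and only if the depth is at least $3$}. In particular, no truly exponential lower bound on $k$-CNFs can hold for depth-$3$ IPS in characteristic zero, or for multilinear-formula IPS over any field.

Our method also has a consequence outside proof complexity. Valiant~\cite{Val77} proved that a circuit of size $O(n)$ and depth $O(\log n)$ is equivalent to an OR of CNFs of total size $2^{O(n/\log\log n)}$. Whether a subexponential depth-$3$ simulation exists without the bound on the depth is a long-standing question. For unrestricted circuits of size $s$, Golovnev, Kulikov and Williams~\cite{GKW21} obtained an OR of $2^{s/3.9}$ CNFs of width $16$. We get a subexponential bound for all circuits, with a parity at the top.

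\begin{theorem}\label{thm:boolean}
Let $f : \bool^n \to \bool$ be computed by a circuit with $s \geq n$ gates of fan-in two, of any depth.
\begin{itemize}
\item $f$ is the XOR of $2^{O(s/(\log s)^c)}$ CNFs of width at most $s/\log s$.
\item The multilinear extension of $f$ has a $\Sigma\Pi\Sigma$ formula over $\Q$ of size $2^{O(s/(\log s)^c)}$.
\end{itemize}
\end{theorem}

Hence a $2^{\Omega(n)}$ lower bound in either of these depth-$3$ models implies an $\Omega(n (\log n)^c)$ lower bound for general Boolean circuits. Our proof relies on cancellation, and it does not settle the original question with an OR at the top.

\subsection{Proof Techniques}

Every falsifying assignment has a first violated clause. Grochow and Pitassi~\cite{GP18} turned this observation into an IPS certificate, whose coefficients are multilinear extensions of $k$-CNFs. By the sparsification lemma~\cite{IPZ01,DHMTW14}, it is enough to find shallow circuits for the multilinear extension of a \emph{sparse} $k$-CNF. Such a polynomial is the value of a tensor network of bounded degree in which each variable appears in the table of only one vertex.

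We would like to merge the vertices into many small classes and sum over the edges between classes. This gives a sum of products of polynomials in few variables, with one product for each assignment to those edges. On an expander, however, every such partition leaves a linear number of edges.

The way around this is the crossing identity of~\cite{Cla26}, which we use in the form given in~\cite{Gas26}. Place the vertices in a grid. The two diagonals of a rectangle can be replaced by a sum of two gadgets, one of reduced rank across the rows and the other of reduced rank across the columns. In each resulting term we merge either the rows or the columns, and the number of edges drops by a constant factor. Different terms use different partitions, which is why expansion is no obstacle. The identity and this grid recursion are due to~\cite{Cla26}, where they are used to compute a number. We run the recursion on polynomials, keep the number of \emph{variables} at each vertex balanced along with its degree, and stop while many vertices remain. The outcome is Theorem~\ref{thm:structure}, a sum of $2^{o(n)}$ products whose factors involve disjoint sets of $o(n)$ variables. Sums of products of this general shape also occur in the interpolation algorithm of~\cite{Ope26} (see~\cite{DL26}) and in depth reduction for multilinear circuits~\cite{KOS19}.

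Expanding each factor into monomials gives depth $4$. For depth $3$, we write each factor as a sum of powers of affine forms~\cite{Fis94} and recover the product by interpolation from products of affine forms, in the manner of~\cite{Shp02,GKKS16}. A factor has few \emph{variables}, and not merely low degree. This removes the $\log n$ loss of the general chasm theorem.

\subsection{Organization}
Section~\ref{sec:prelim} defines IPS and networks. Section~\ref{sec:structure} proves the structure theorem, which holds for any sparse network. Section~\ref{sec:refute} applies it to $k$-CNFs, with Theorem~\ref{thm:four} in Section~\ref{subsec:four} and Theorem~\ref{thm:three} in Section~\ref{subsec:three}. Theorem~\ref{thm:boolean} is proved in Appendix~\ref{app:boolean}. Apart from the sparsification lemma, the proofs of the upper bounds are self-contained.

\section{Preliminaries}\label{sec:prelim}

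\paragraph{CNFs and Multilinear Extensions.}
A $k$-CNF is a conjunction of distinct clauses with at most $k$ literals each, and no clause mentions a variable twice. Its \emph{length} is the total number of literal occurrences. We write $[P]$ for the $0/1$ indicator of a statement $P$. The \emph{multilinear extension} of $h : \bool^n \to \Z$ is the unique multilinear polynomial that agrees with $h$ on $\bool^n$, namely
\[
\tilde h(x) = \sum_{a \in \bool^n} h(a) \prod_{i : a_i = 1} x_i \prod_{i : a_i = 0} (1 - x_i).
\]
We identify a CNF with its indicator function.

\paragraph{Arithmetic Circuits.}
Gates have unbounded fan-in, sum gates take arbitrary linear combinations, and size is the number of wires. A $\Sigma\Pi\Sigma$ formula is a sum of products of affine forms. A $\Sigma\Pi\Sigma\Pi$ formula is a sum of products of polynomials, each written as a sum of monomials. A formula is \emph{syntactically multilinear} if the inputs of every product gate involve pairwise disjoint sets of variables.

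\paragraph{The Ideal Proof System.}
Let $F = C_1 \wedge \dots \wedge C_m$. The \emph{clause polynomial} of $C_j$ is
\[
f_j = \prod_{x_i \in C_j} (1 - x_i) \prod_{\neg x_i \in C_j} x_i,
\]
which on $\bool^n$ is the indicator that $C_j$ is false. An \emph{IPS refutation} of $F$ is a circuit computing a polynomial $P(x, y_1, \dots, y_m)$ such that
\[
P(x, 0, \dots, 0) = 0 \qquad \text{and} \qquad P(x, f_1(x), \dots, f_m(x)) = 1
\]
as formal identities. One may also allow placeholder variables for the \emph{Boolean axioms} $x_i^2 - x_i$, which can only shorten refutations. The refutation is \emph{linear} if $P = \sum_j y_j h_j(x)$. The next claim is a standard consequence of Nullstellensatz degree lower bounds. We include a proof in Appendix~\ref{app:two}.

\begin{claim}\label{claim:two}
Over any field, there are unsatisfiable $6$-CNFs with $n$ variables and $O(n)$ clauses whose depth-$2$ IPS refutations all have size $2^{\Omega(n)}$, even with Boolean axioms.
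\end{claim}

\paragraph{Networks.}
A \emph{network} $\caln$ over the variables $x_1, \dots, x_n$ is a loopless multigraph $(V, E)$ with the following data. Each vertex $v$ \emph{owns} a set $X_v$ of variables, and these sets are pairwise disjoint. Each vertex $v$ also has a \emph{table} $t_v$, which maps every assignment of bits to the set $\delta(v)$ of its edges to a multilinear polynomial in $\Z[X_v]$. The \emph{value} of the network is
\[
\val(\caln) = \sum_{a \in \bool^E} \prod_{v \in V} t_v(a|_{\delta(v)}).
\]
For reals $W \geq K \geq 1$, we call $\caln$ a \emph{$(W,K)$-network} if $|E| \leq W$ and every vertex satisfies
\[
\deg(v) \leq W/K \qquad \text{and} \qquad |X_v| \leq n/K.
\]
The value is linear in each table, and it is preserved by the following two operations.
\begin{itemize}
\item \emph{Merging.} Replace a set of vertices by one vertex that owns all of their variables. Its table is the product of their tables, summed over the edges inside the set. The entries are multilinear because the sets $X_v$ are disjoint.
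\item \emph{Splitting.} Suppose that $X_v = \emptyset$, that $\delta(v)$ is the disjoint union of $A$ and $B$, and that $t_v(a) = \sum_{i=1}^R \alpha_i(a|_A) \beta_i(a|_B)$ for integer-valued functions $\alpha_i, \beta_i$. We then say that $t_v$ has \emph{rank at most $R$} across $(A \mid B)$. Replace $v$ by two vertices, incident to $A$ and to $B$ respectively, and join them by $\lceil \log R \rceil$ new edges that spell out $i$ in binary. Their tables are given by the $\alpha_i$ and the $\beta_i$, and vanish on unused strings. One can always take $R = 2^{|A|}$.
\end{itemize}

\paragraph{Sparsification.}
We use the sparsification lemma of Impagliazzo, Paturi and Zane~\cite{IPZ01} in its disjoint form~\cite{DHMTW14}. The quantitative statement below follows from~\cite[Lemma 6.3]{Ope26}; see~\cite[Section 2.2]{Gas26}. The version in~\cite{DHMTW14} is enough for bounds of the form $2^{o(n)}$.

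\begin{lemma}\label{lem:sparse}
Fix $k \geq 2$. For every $\epsilon \in \{1/2, 1/4, \dots\}$ and every $k$-CNF $G$ on $n$ variables, there are $k$-CNFs $G_1, \dots, G_t$ on the same variables such that $G = G_1 + \dots + G_t$ as functions $\bool^n \to \Z$. Moreover, $t \leq 2^{\epsilon n} (n/\epsilon)^{O_k(1)}$, and each variable occurs in $O_k(\epsilon^{-k})$ clauses of each $G_i$.
\end{lemma}

\section{Sums of Products from Sparse Networks}\label{sec:structure}

A \emph{block product} in $x_1, \dots, x_n$ is a product of at most $\sqrt n$ multilinear integer polynomials that depend on pairwise disjoint sets of at most $n/\log n$ variables each. In this section we write the value of any sparse network as a short sum of block products.

We need two lemmas. The first concerns the \emph{crossing function}
\[
T(p, q, u, v) = [p = v] \, [q = u], \qquad p, q, u, v \in \bool^\lambda.
\]
Think of $p, q$ as the top left and top right corners of a rectangle, and of $u, v$ as the bottom left and bottom right corners. Then $T$ checks agreement along both diagonals. The lemma is due to~\cite{Cla26} and appears as Lemma 8 of~\cite{Gas26}. For completeness we prove it in Appendix~\ref{app:crossing}.

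\begin{lemma}[Crossing]\label{lem:crossing}
There are integer-valued functions $T_\row$ and $T_\col$ with $T = T_\row + T_\col$ such that $T_\row$ has rank at most $12^{\lambda/2}$ across $(p, q \mid u, v)$ and $T_\col$ has rank at most $12^{\lambda/2}$ across $(p, u \mid q, v)$.
\end{lemma}

The second lemma arranges a network so that nearly all edges are paired up in crossings. Suppose the vertices are placed in the cells of a $g \times g$ grid. An edge is \emph{aligned} if its endpoints lie in the same row or in the same column. A \emph{rectangle} is a choice of two rows and two columns, so there are at most $g^4/4$ rectangles. Every edge that is not aligned lies on a diagonal of exactly one rectangle. Let $d_Q$ and $d'_Q$ be the numbers of edges on the two diagonals of the rectangle $Q$. A random placement has the properties below, as we check in Appendix~\ref{app:placement}.

\begin{lemma}[Placement]\label{lem:placement}
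Let $g \geq 400$ be an integer and $K \geq g^6$. The vertices of any $(W,K)$-network can be placed in a $g \times g$ grid so that:
\begin{enumerate}
\item[(a)] At most $W/100$ edges are aligned.
\item[(b)] $\sum_Q |d_Q - d'_Q| \leq W/100$.
\item[(c)] The vertices of any row, and of any column, have total degree at most $3W/g$ and own at most $2n/g$ variables.
\end{enumerate}
\end{lemma}

Together, the two lemmas remove a constant fraction of the edges while keeping every vertex small.

\begin{lemma}\label{lem:round}
Let $K \geq 21^{12}$. The value of a $(W,K)$-network is the sum of the values of at most $2^K$ networks, each of which is a $(0.98\,W, K^{1/12})$-network with at most $K$ vertices.
\end{lemma}

\begin{proof}
Let $g = \lfloor K^{1/6} \rfloor$. Then $g \geq 441$, $g^6 \leq K \leq W$ and $g \geq 7 K^{1/12}$. Place the vertices as in Lemma~\ref{lem:placement} and merge each cell into one vertex. An empty cell becomes an isolated vertex with table $1$.

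\paragraph{Inserting the crossings.}
For each rectangle $Q$, let $\lambda_Q = \max(d_Q, d'_Q)$. Add dummy edges to the smaller diagonal until both diagonals have $\lambda_Q$ edges, and let the tables at their endpoints vanish unless all dummy bits are $0$. The value does not change. By (b),
\[
\Lambda := \sum_Q \lambda_Q = \frac12 \sum_Q \left( d_Q + d'_Q + |d_Q - d'_Q| \right) \leq 0.505\,W.
\]
For each $Q$ with $\lambda_Q \geq 1$, replace the edges on its diagonals by a new vertex $z_Q$ that owns no variables. It is joined to each of the four corners by $\lambda_Q$ edges, and its table is the crossing function with $\lambda = \lambda_Q$. Again the value does not change.

By Lemma~\ref{lem:crossing} and linearity, the value equals $\sum_\sigma \val(\caln_\sigma)$. Here $\sigma$ assigns $\row$ or $\col$ to each of these rectangles, and in $\caln_\sigma$ the vertex $z_Q$ has table $T_{\sigma(Q)}$. There are at most $2^{g^4/4} \leq 2^K$ choices of $\sigma$.

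\paragraph{Merging rows or columns.}
Fix $\sigma$. One of the two types of rectangles contributes at least $\Lambda/2$ to $\Lambda$. We assume that it is $\row$; otherwise exchange rows and columns in what follows. Split each $z_Q$ into a top vertex and a bottom vertex, joined by as few edges as possible, say $\ell_Q$. We always have $\ell_Q \leq 2\lambda_Q$. If $\sigma(Q) = \row$, then also $\ell_Q \leq 1.8\,\lambda_Q + 1$, since $\log 12 < 3.6$.

Now merge each row into one vertex, together with the halves of the vertices $z_Q$ that are attached to that row. The resulting network has $g \leq K$ vertices and value $\val(\caln_\sigma)$. Its edges are the $\ell_Q$ new edges of each rectangle and some of the aligned edges. By (a), their number is at most
\[
\left( 2\Lambda - 0.2 \cdot \frac{\Lambda}{2} + \frac{g^4}{4} \right) + \frac{W}{100}
\;\leq\; 0.9595\,W + \frac{W}{4g^2} + 0.01\,W \;\leq\; 0.98\,W.
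\]

It remains to bound the size of a merged row. If a rectangle $Q$ uses this row, then each of its $d_Q + d'_Q$ original diagonal edges has an endpoint in the row, and $\ell_Q \leq 2(d_Q + d'_Q)$. So the degree of the merged row is at most twice the total degree of the original vertices in it. By (c), the degree is at most $6W/g \leq 0.98\,W/K^{1/12}$. Also by (c), the merged row owns at most $2n/g \leq n/K^{1/12}$ variables.
\end{proof}

Iterating Lemma~\ref{lem:round} gives the structure theorem.

\begin{theorem}\label{thm:structure}
Let $n$ be sufficiently large and $W \geq n$. The value of any $(W, \sqrt n)$-network over $n$ variables is a sum of $2^{O(W/(\log n)^c)}$ block products.
\end{theorem}

\begin{proof}
Let $t = \lfloor \log_{12} \sqrt{\log n} \rfloor \geq 1$, and set $W_i = 0.98^i\, W$ and $K_i = (\sqrt n)^{12^{-i}}$. For $i \leq t$ we have $\log K_i \geq \frac12 \sqrt{\log n}$. Hence $K_i \geq \max(21^{12}, \log n)$ once $n$ is large, and Lemma~\ref{lem:round} can be applied $t$ times. This writes the value as a sum of at most $2^{t \sqrt n}$ values of $(W_t, K_t)$-networks, each with at most $\sqrt n$ vertices.

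Every vertex of these networks owns at most $n/K_t \leq n/\log n$ variables. So, by the definition of the value, each network is a sum of at most $2^{W_t}$ block products. Finally,
\[
\frac{\log(1/0.98)}{2 \log 12} > 0.004 = c,
\]
which gives $W_t = O(W/(\log n)^c)$. Since $W \geq n$, the term $t\sqrt n$ is of lower order.
\end{proof}

We will use the theorem through the following corollary. The auxiliary variables $z$ are needed only for Theorem~\ref{thm:boolean}.

\begin{corollary}\label{cor:cnf}
Fix $k$ and let $n$ be sufficiently large. Let $\Psi(x, z)$ be a $k$-CNF of length $L$, where $x = (x_1, \dots, x_n)$ and every variable of $z$ occurs in $\Psi$. Let $h(a)$ be the number of assignments to $z$ that satisfy $\Psi(a, z)$. Then $\tilde h$ is a sum of $2^{O((n+L)/(\log n)^c)}$ block products.
\end{corollary}

\begin{proof}
We build a network with value $\tilde h$. Each clause gets a vertex. A variable with $e \geq 1$ occurrences gets a path of $e$ vertices, each joined to the clause vertex of one occurrence. The table of a clause vertex is $1$ if the bits on its edges satisfy the clause, and $0$ otherwise. The table of a path vertex is $1$ if all of its edges carry the same bit, and $0$ otherwise. The first vertex on the path of $x_i$ owns $x_i$, and we multiply its table by $x_i$ when the common bit is $1$ and by $1 - x_i$ when it is $0$. No other vertex owns a variable.

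The edge assignments with nonzero contribution correspond to the satisfying assignments of the variables that occur in $\Psi$. A variable $x_i$ that does not occur contributes the factor $x_i + (1 - x_i) = 1$ to $\tilde h$. Hence the value is $\tilde h$. The network has at most $2L$ edges and maximum degree at most $\max(k, 3)$. It is therefore an $(n + 2L, \sqrt n)$-network, and Theorem~\ref{thm:structure} applies.
\end{proof}

\section{Refuting $k$-CNF Formulas}\label{sec:refute}

We now turn block products into refutations. The following lemma is common to both theorems. Its certificate is the one of Grochow and Pitassi~\cite{GP18}.

\begin{lemma}\label{lem:certificate}
Fix $k \geq 3$, and let $F = C_1 \wedge \dots \wedge C_m$ be an unsatisfiable $k$-CNF on $n$ variables, with $n$ sufficiently large. There are polynomials $h_1, \dots, h_m \in \Z[x]$ with $\sum_j f_j h_j = 1$ such that each $h_j$ is a sum of
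\[
2^{O_k(n/(\log n)^{c/(k+1)})}
\]
block products. If $m = O(n)$, then $2^{O_k(n/(\log n)^c)}$ block products suffice.
\end{lemma}

\begin{proof}
There is one assignment to the variables of $C_j$ that falsifies it. Let $F_j$ be the restriction of $C_1 \wedge \dots \wedge C_{j-1}$ by this assignment, viewed as a $k$-CNF on all $n$ variables. Let $h_j$ be its multilinear extension. Then $h_j$ does not depend on the variables of $C_j$, so $f_j h_j$ is multilinear. On $\bool^n$, it is the indicator that $C_j$ is the first false clause. As $F$ is unsatisfiable, the multilinear polynomial $\sum_j f_j h_j$ equals $1$ on $\bool^n$, and hence equals $1$ identically.

If $m = O(n)$, apply Corollary~\ref{cor:cnf} to $F_j$. In general, let $\epsilon \leq 1/2$ be a power of two with $\epsilon = \Theta((\log n)^{-c/(k+1)})$. By Lemma~\ref{lem:sparse}, $h_j$ is the sum of the multilinear extensions of $2^{O_k(\epsilon n)}$ formulas, each of length $O_k(\epsilon^{-k} n)$. Since
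\[
\frac{\epsilon^{-k} n}{(\log n)^c} = O_k(\epsilon n),
\]
Corollary~\ref{cor:cnf} writes each of these extensions as a sum of $2^{O_k(\epsilon n)}$ block products.
\end{proof}

\subsection{Depth 4 over Every Field}\label{subsec:four}

A factor of a block product has at most $2^{n/\log n}$ monomials. So a block product has a syntactically multilinear $\Pi\Sigma\Pi$ formula of size $2^{O(n/\log n)}$ with integer constants.

\paragraph{Proof of Theorem~\ref{thm:four}.}
Let $P = \sum_j y_j h_j$, with $h_j$ from Lemma~\ref{lem:certificate}. Then $P(x, 0) = 0$ and $P(x, f(x)) = 1$ over $\Z$, and therefore over every field. Write each $h_j$ as a sum of block products, and add $y_j$ as one more input to the top gate of each of these products. This gives a syntactically multilinear $\Sigma\Pi\Sigma\Pi$ formula for $P$. As $m \leq (2n+1)^k$, its size is as claimed. \qed

\subsection{Depth 3 in Characteristic Zero}\label{subsec:three}

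To save one more layer, we need a depth-$3$ formula for a single block product.

\begin{lemma}\label{lem:three}
Let $g_1, \dots, g_r$ be multilinear integer polynomials, each depending on at most $b$ variables. Then $g_1 \cdots g_r$ has a $\Sigma\Pi\Sigma$ formula over $\Q$ of size $2^{O(r + b)}$.
\end{lemma}

\begin{proof}
Increasing $b$ by one if necessary, we may assume that $b$ is odd.

\paragraph{Sums of powers.}
Each $g_j$ has at most $2^b$ monomials. A monomial, together with its coefficient, is a product $u_1 \cdots u_b$ in which every $u_i$ is an integer or an integer multiple of a variable. We have the polarization identity
\[
2^b\, b!\; u_1 \cdots u_b = \sum_{s \in \{\pm 1\}^b} s_1 \cdots s_b \, (s_1 u_1 + \dots + s_b u_b)^b .
\]
Indeed, the sum over $s$ kills every monomial in which some $u_i$ has even degree, and the only remaining monomial of degree $b$ is $u_1 \cdots u_b$. Since $b$ is odd, the sign $s_1 \cdots s_b$ can be moved inside the power. Padding with zero forms, we obtain
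\[
G_j := 2^b\, b!\; g_j = \sum_{i=1}^{4^b} \ell_{ji}^{\,b},
\]
where each $\ell_{ji}$ is an integer affine form in at most $b$ variables.

\paragraph{Products of affine forms.}
For new indeterminates $\tau$ and $w$, define
\[
P_j(\tau, w) = \prod_{i=1}^{4^b} \prod_{e=0}^{b-1} \left( 1 + w^e \tau\, \ell_{ji} \right), \qquad
R(\tau, w) = \prod_{j=1}^r \left( P_j(\tau, w) - 1 \right).
\]
Let $\omega$ be a primitive $b$-th root of unity. For odd $b$ we have $\prod_{e=0}^{b-1} (1 + \omega^e z) = 1 + z^b$. Therefore
\[
P_j(\tau, \omega) = \prod_{i} \left( 1 + \tau^b \ell_{ji}^{\,b} \right) \equiv 1 + \tau^b G_j \pmod{\tau^{2b}},
\]
and the coefficient of $\tau^{br}$ in $R(\tau, \omega)$ is $G_1 \cdots G_r$.

\paragraph{Interpolation over $\Q$.}
Let $D = r b\, 4^b$. The polynomial $R$ has degree at most $D$ in $\tau$ and at most $bD$ in $w$. Let $\phi : \Q(\omega) \to \Q$ extract the coefficient of $1$ in the power basis, so that $\phi$ is $\Q$-linear and fixes $\Q$. On polynomials $H \in \Q[\tau, w]$ within these degree bounds, consider the linear functional
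\[
H \longmapsto \phi\left( \text{coefficient of } \tau^{br} \text{ in } H(\tau, \omega) \right).
\]
Such a polynomial is determined by its values on $\{0, \dots, D\} \times \{0, \dots, bD\}$. So the functional equals $\sum_{\alpha, \beta} \gamma_{\alpha\beta} H(\alpha, \beta)$ for some rationals $\gamma_{\alpha\beta}$, where $(\alpha,\beta)$ ranges over this grid. Applying it to the coefficient of each $x$-monomial of $R$ gives
\[
G_1 \cdots G_r = \sum_{\alpha, \beta} \gamma_{\alpha\beta}\, R(\alpha, \beta)
= \sum_{\alpha, \beta} \sum_{J \subseteq \{1, \dots, r\}} (-1)^{r - |J|}\, \gamma_{\alpha\beta} \prod_{j \in J} P_j(\alpha, \beta).
\]
The right side is a linear combination of $2^r (D+1)(bD+1)$ products. Each product has at most $D$ affine factors, and each factor involves at most $b$ variables. Dividing by $(2^b\, b!)^r$ completes the proof.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:three}.}
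Take $P = \sum_j y_j h_j$ as before. By Lemma~\ref{lem:three} with $r \leq \sqrt n$ and $b \leq n/\log n$, each block product in $h_j$ has a $\Sigma\Pi\Sigma$ formula over $\Q$ of size $2^{O(n/\log n)}$. Add $y_j$ as one more affine factor to every product gate of these formulas, and combine all the top sums into one. The result is a $\Sigma\Pi\Sigma$ formula for $P$ of the claimed size. It is a valid refutation over every field that contains $\Q$. \qed

\paragraph{Bit length of the constants.}
Let $\|t_v\|$ be the sum of the absolute values of all coefficients in all entries of a table, and consider $\prod_v \max(1, \|t_v\|)$. For the network of Corollary~\ref{cor:cnf} this product is $2^{O(L)}$. Merging and padding do not increase it. The two halves of a crossing, as constructed in Appendix~\ref{app:crossing}, have norm $2^{O(\lambda_Q)}$, so one application of Lemma~\ref{lem:round} multiplies the product by $2^{O(W)}$. Hence all coefficients in our block products have $\mathrm{poly}(n)$ bits. The numbers $\gamma_{\alpha\beta}$ solve a linear system of dimension $\mathrm{poly}(D)$ whose entries have $\mathrm{poly}(D)$ bits, and $D = 2^{O(n/\log n)}$. Charging constants by their bit length thus costs only a factor of $2^{O(n/\log n)}$.

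\section{Conclusion}

We have shown that, in characteristic zero, truly exponential IPS lower bounds for $k$-CNFs stop at depth $2$, and that every linear-size Boolean circuit has a subexponential depth-$3$ simulation with a parity gate at the top. Our certificates are polynomial identities, and we do not know how to derive them in subexponential size in bounded-depth Frege, with or without parity gates. It also remains open whether the top XOR in Theorem~\ref{thm:boolean} can be replaced by an OR. Finally, our method needs a network with nearly linearly many edges, so it does not give depth-$3$ formulas of size $2^{o(n)}$ for the $n \times n$ permanent.

\appendix

\section{Depth 2 and the Nullstellensatz System}\label{app:two}

\begin{claim*}[Restatement of Claim~\ref{claim:two}]
Over any field, there are unsatisfiable $6$-CNFs with $n$ variables and $O(n)$ clauses whose depth-$2$ IPS refutations all have size $2^{\Omega(n)}$, even with Boolean axioms.
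\end{claim*}

\begin{proof}
By~\cite{AR03}, there are $\gamma > 0$ and unsatisfiable $3$-CNFs $\Phi$, with $N$ variables and $O(N)$ clauses, that have no Nullstellensatz refutation of degree less than $\gamma N$. Replace each variable by the XOR of a pair of new variables, and expand each clause into at most $8$ clauses. This gives a $6$-CNF $F$ on $n = 2N$ variables.

Suppose first that a refutation $P$ of $F$ is a product of affine forms. Since $P(x, 0) = 0$, some factor is a linear form in the placeholders alone. After the axioms are substituted the product is $1$, so this factor becomes a nonzero constant. A multiple of it is then a refutation. It therefore suffices to consider refutations that are sums of $S$ monomials.

Every monomial contains a placeholder. Substitute the axioms and evaluate on $\bool^n$. Each monomial becomes a scalar multiple, possibly zero, of the indicator of a subcube on which some clause of $F$ is false. These functions sum to $1$.

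Independently in each pair, choose one of the two variables at random and fix it to a random bit. Let $D = \lfloor \gamma N \rfloor$. A subcube that fixes variables in at least $D$ pairs is consistent with this restriction with probability at most $(3/4)^D$. If $S < (4/3)^D$, then some restriction kills all such subcubes. After negating some of the remaining variables, the restricted formula is $\Phi$. Each surviving indicator is then a multilinear polynomial of degree less than $D$ that is divisible by a clause polynomial of $\Phi$. A linear combination of these polynomials equals $1$ on the cube, and hence identically. This contradicts the choice of $\Phi$, so $S \geq (4/3)^D$.
\end{proof}

\section{Proof of the Crossing Lemma}\label{app:crossing}

We follow the argument of~\cite{Cla26,Gas26}.

\begin{lemma*}[Restatement of Lemma~\ref{lem:crossing}]
There are integer-valued functions $T_\row$ and $T_\col$ with $T = T_\row + T_\col$ such that $T_\row$ has rank at most $12^{\lambda/2}$ across $(p, q \mid u, v)$ and $T_\col$ has rank at most $12^{\lambda/2}$ across $(p, u \mid q, v)$.
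\end{lemma*}

\begin{proof}
For single bits $p, q, u, v$ we have
\[
[p = v]\,[q = u] = [p = u]\,[q = v] - (q - p)(v - u).
\]
If $p = q$ or $u = v$, both sides are the indicator that all four bits agree. Otherwise, either $(u, v) = (p, q)$ and the identity reads $0 = 1 - 1$, or $(u, v) = (q, p)$ and it reads $1 = 0 + 1$.

For strings, put $A_i = [p_i = u_i][q_i = v_i]$ and $B_i = -(q_i - p_i)(v_i - u_i)$. Multiplying the identity over all coordinates gives
\[
T = \sum_{S \subseteq \{1, \dots, \lambda\}} T^S, \qquad T^S = \prod_{i \in S} B_i \prod_{i \notin S} A_i.
\]
Let $T_\row$ be the sum of the terms with $|S| \geq \lambda/2$, and let $T_\col$ be the sum of the others.

The integer-valued functions of two bits $(p, q)$ have the $\Z$-basis $\{q - p,\ 1,\ p,\ pq\}$. So any integer-valued function of the four strings can be written as
\[
\sum_{\psi} \Big( \prod_{i} \psi_i(p_i, q_i) \Big) \beta_\psi(u, v),
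\]
where $\psi$ ranges over words of length $\lambda$ in this basis and each $\beta_\psi$ is integer-valued. In $T^S$, only words with $\psi_i = q - p$ for all $i \in S$ occur. Hence $T_\row$ uses only words with at most $\lambda/2$ other letters. The number of such words is
\[
\sum_{h \leq \lambda/2} \binom{\lambda}{h} 3^h \leq 2^\lambda\, 3^{\lambda/2} = 12^{\lambda/2}.
\]

For $T_\col$, use the $\Z$-basis of functions of $(p, u)$ that consists of $[p = u]$ and the indicators of $(0,0)$, $(0,1)$ and $(1,0)$. In $T^S$, only words with the letter $[p = u]$ at every $i \notin S$ occur. As $|S| < \lambda/2$, the same count applies. All functions in both decompositions have absolute value $2^{O(\lambda)}$.
\end{proof}

\section{Properties of Random Placements}\label{app:placement}

\begin{lemma*}[Restatement of Lemma~\ref{lem:placement}]
Let $g \geq 400$ be an integer and $K \geq g^6$. The vertices of any $(W,K)$-network can be placed in a $g \times g$ grid so that:
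\begin{enumerate}
\item[(a)] At most $W/100$ edges are aligned.
\item[(b)] $\sum_Q |d_Q - d'_Q| \leq W/100$.
\item[(c)] The vertices of any row, and of any column, have total degree at most $3W/g$ and own at most $2n/g$ variables.
\end{enumerate}
\end{lemma*}

\begin{proof}
Place each vertex in a uniformly random cell, independently. From the definition of a $(W,K)$-network,
\[
\sum_v \deg(v)^2 \leq \frac{2W^2}{K} \qquad \text{and} \qquad \sum_v |X_v|^2 \leq \frac{n^2}{K}.
\]

An edge is aligned with probability at most $2/g$. By Markov's inequality, (a) fails with probability at most $200/g$.

An edge lies on a given diagonal with probability $2/g^4$. For edges with no common endpoint these events are independent, and the covariance of any two of them is at most $2/g^4$. At most $\sum_v \deg(v)^2$ ordered pairs of edges share an endpoint. So $d_Q$ and $d'_Q$ each have variance at most $4W^2/(K g^4)$. They also have the same mean, and therefore
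\[
\E \sum_Q |d_Q - d'_Q| \leq \frac{g^4}{4} \cdot \frac{4W}{g^2 \sqrt K} = \frac{g^2 W}{\sqrt K} \leq \frac{W}{g}.
\]
Thus (b) fails with probability at most $100/g$.

The total degree of a row has mean at most $2W/g$ and variance at most $2W^2/(Kg)$. By Chebyshev's inequality and a union bound, it exceeds $3W/g$ in some row with probability at most $2g^2/K$. In the same way, some row owns more than $2n/g$ variables with probability at most $g^2/K$. Columns are symmetric, so (c) fails with probability at most $6g^2/K \leq 6/g^4$.

The three failure probabilities sum to at most $300/g + 6/g^4 < 1$.
\end{proof}

\section{Proof of Theorem~\ref{thm:boolean} for Boolean Circuits}\label{app:boolean}

We may assume that $s$ is large. Adding unused inputs, we may also assume that $n = s$. Introduce a variable $z_i$ for each gate. Let $\Psi(x, z)$ contain, for each gate, at most four clauses of width at most three stating that $z_i$ is computed correctly, together with a unit clause stating that the output is $1$. Then $\Psi$ has length at most $12s + 1$. For each $a \in \bool^n$, the number of assignments to $z$ that satisfy $\Psi(a, z)$ is exactly $f(a)$. By Corollary~\ref{cor:cnf}, the polynomial $\tilde f$ is a sum of $2^{O(s/(\log s)^c)}$ block products.

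For the first statement, evaluate this identity on $\bool^n$ and reduce it modulo $2$. Each factor of a block product becomes a Boolean function of at most $s/\log s$ variables. It is therefore a CNF of width at most $s/\log s$ with at most $2^{s/\log s}$ clauses. A block product becomes the conjunction of at most $\sqrt s$ such CNFs, which is again a CNF of the same width. The outer sum becomes an XOR, and the total size is $2^{O(s/(\log s)^c)}$.

For the second statement, apply Lemma~\ref{lem:three} to each block product and combine the top sums. This multiplies the size by $2^{O(s/\log s)}$. \qed

\end{document}
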